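# The sharp homology sphere theorem for $k$-positive curvature operators in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed orientable Riemannian manifold of dimension $n\ge44$ with $(n-1)$-positive curvature operator is a rational homology sphere. The number $n-1$ is optimal; the best previous result required $(\lceil n/2\rceil+\varepsilon)$-positivity. In every dimension we show that $\frac{p(n-p)}4$-positivity forces $b_p=0$, which is optimal up to the factor 4. We also show that $(n-1)$-positivity forces $b_2=0$ for $n\ge8$, answering a question of Petersen and Wink in these dimensions.

## 1. Introduction

Manifolds are connected. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the curvature operator $R$ of $(M^n,g)$, normalized so that $R=\mathrm{Id}$ on the unit sphere. For real $0<k\le\binom n2$ put
$$\Sigma_k=\lambda_1+\dots+\lambda_{\lfloor k\rfloor}+(k-\lfloor k\rfloor)\lambda_{\lceil k\rceil}.$$
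The curvature operator is *$k$-positive* if $\Sigma_k>0$ and *$k$-nonnegative* if $\Sigma_k\ge0$. These conditions weaken as $k$ grows. The basic problem is to find the largest $k$ for which the classical consequences of positive curvature operator survive.

### Previous results

Meyer [M] proved that closed orientable manifolds with positive curvature operator are rational homology spheres. Böhm and Wilking [BW] proved that closed manifolds with 2-positive curvature operator are diffeomorphic to space forms.

Petersen and Wink [PW] showed that $(n-p)$-positivity implies $b_p=0$ for $1\le p\le n/2$. Thus $\lceil n/2\rceil$-positivity gives a rational homology sphere. Their method also gives Tachibana-type rigidity. Colombo, Mariani and Rigoli [CMR] obtained this for harmonic curvature with $k=\lfloor\frac{n-1}2\rfloor$, and Li and Petersen [LP] reached $k=\frac{2(n-1)}3$ for Einstein metrics.

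Petersen and Wink asked whether closed simply connected manifolds with $(n-1)$-positive curvature operator can have large $b_2$. They also showed that the curvature term of the Bochner formula on 2-forms can be negative under this hypothesis.

Using the first Bianchi identity, Wink [W] improved $n-p$ to $n-p+\varepsilon$ for $3\le p\le n/2$ and some $\varepsilon>0$. He conjectured that $\frac{p(n-p)}2$-positivity implies $b_p=0$ for $2\le p\le n-2$, and in particular that $(n-2)$-positivity gives a rational homology sphere. He proved this for $n=6$.

### New results

**Theorem A.** *Let $M$ be closed, of dimension $n\ge44$, with $(n-1)$-nonnegative curvature operator. Then either $b_p(M)=0$ for all $0<p<n$, or $\lambda_1=\dots=\lambda_{n-1}=0$ at every point. In particular, if $M$ is orientable and its curvature operator is $(n-1)$-positive, then $M$ is a rational homology sphere.*

The threshold is sharp, since $S^1\times S^{n-1}$ is $k$-positive for every real $k>n-1$. In these dimensions Theorem A proves, and goes beyond, the homology sphere statement conjectured in [W].

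**Theorem B.** *Let $M^n$ be closed and $0<p<n$. If the curvature operator is $\frac{p(n-p)}4$-nonnegative, then every harmonic $p$-form is parallel. If it is also $\frac{p(n-p)}4$-positive at one point, then $b_p(M)=0$. For every $n\ge5$, a closed orientable manifold with $(n-4)$-positive curvature operator is a rational homology sphere.*

In the middle degree this raises the admissible $k$ from about $n/2$ to $n^2/16$. The order of growth is optimal, since $S^p\times S^{n-p}$ is $k$-positive for $k>p(n-p)$.

**Theorem C.** *A closed manifold of dimension $n\ge4$ with $(\frac{5n}4-3)$-positive curvature operator has $b_2=0$. In particular, $(n-1)$-positivity implies $b_2=0$ when $n\ge8$.*

The proofs have two ingredients. The first is algebraic. Write the Hodge Laplacian as $\nabla^*\nabla+\mathcal W(R)$. Let $R=R_+-R_-$ be the decomposition into positive and negative parts, and let $|R|=R_++R_-$.

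**Theorem D.** *For every algebraic curvature operator $R$, in every dimension and on forms of every degree,*
$$\mathcal W(R)\ \ge\ -4\operatorname{tr}R_-.$$

The estimate of [PW] amounts to this inequality with $\min(p,n-p)$ in place of 4, and that is optimal without the Bianchi identity. By convex duality, the algebraic conjecture of [W] is the same inequality with the constant 2.

The second ingredient is global. We recover an additional curvature term from the gradient term $\int|\nabla\omega|^2$, which the Bochner technique normally discards (Proposition 3). This overcomes the pointwise obstruction found in [PW].

We do not obtain Wink's conjectured constant 2, and we do not claim that the dimension bounds 44 and 8 are optimal. Some dimension restriction is necessary, since $\mathbb{CP}^2$ is 3-positive.

The proof of Theorem D borrows three devices from the theory of fermions. These are the anticommutators of cubic operators (see Erdahl [E] and Christiansen [C]), the double-commutator stability test for a ground state (compare Thouless [T]), and comparison with the nearest Slater determinant. Everything we need from that theory is proved below.

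## 2. Operators on the exterior algebra

Let $V=\mathbb R^n$ with orthonormal basis $e_i$. Identify $\xi=\sum_{i<j}\xi_{ij}e_i\wedge e_j$ with the skew matrix $(\xi_{ij})$, so that $\langle\xi,\zeta\rangle=\frac12\operatorname{tr}(\xi^T\zeta)$. For any matrix $f$ put $\|f\|^2=\operatorname{tr}(f^*f)$. For symmetric $h$ put $\hat h\xi=h\xi+\xi h$. Then $\langle\hat h\xi,\xi\rangle=\operatorname{tr}(h\xi\xi^T)$.

On the full exterior algebra $\Lambda V$, let $\iota_i$ be contraction with $e_i$. Its adjoint is $\iota_i^*=e_i\wedge\cdot$, and
$$\iota_i\iota_j+\iota_j\iota_i=0,\qquad \iota_i\iota_j^*+\iota_j^*\iota_i=\delta_{ij}.$$
Define
$$E(f)=\sum f_{ij}\iota_i^*\iota_j,\qquad F(f)=E(f)-\tfrac12\operatorname{tr}f,\qquad L(\xi)=\tfrac12\sum\xi_{ij}\iota_i^*\iota_j^* .$$
Thus $E(f)$ is the derivation extending $f$, and $L(\xi)$ is exterior multiplication by $\xi$. For real matrices, the anticommutation relations give $E(f)^*=E(f^T)$ and
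$$
\begin{gathered}
[E(f),E(f')]=E([f,f']),\qquad [E(f),L(\xi)]=L(f\xi+\xi f^T),\\
[L(\xi),L(\zeta)]=0,\qquad [L(\xi),L(\zeta)^*]=F(\xi\zeta^T).
\end{gathered}\tag{1}
$$

Write an algebraic curvature operator in any way as $R=\sum_a\epsilon_a\,\xi_a\otimes\xi_a$ with $\epsilon_a=\pm1$. Its Ricci tensor is $\rho=\sum_a\epsilon_a\xi_a\xi_a^T$. The Weitzenböck term is given by Poor's formula ([P]; see also [PW]):
$$\mathcal W(R)=-\sum_a\epsilon_aE(\xi_a)^2.\tag{2}$$
In particular $\mathcal W(R)\ge0$ if $R\ge0$, and $\mathcal W(\mathrm{Id})=p(n-p)$ on $\Lambda^pV$.

The Bianchi identity reads $R_{ijkl}=R_{ikjl}-R_{iljk}$. It has two consequences:
$$\sum_a\epsilon_a\,\xi_a\zeta\xi_a^T=R\zeta\qquad(\zeta\in\Lambda^2V),\tag{3}$$
$$\mathcal W(R)=\sum_a\epsilon_a\Big(|\xi_a|^2-L(\xi_a)L(\xi_a)^*-L(\xi_a)^*L(\xi_a)\Big).\tag{4}$$
For (3), the $(i,j)$ entry of the left side is $\sum R_{ikjl}\zeta_{kl}=\frac12\sum R_{ijkl}\zeta_{kl}$. For (4), the identity $E(f)^2=E(f^2)+\sum f_{ik}f_{jl}\iota_i^*\iota_j^*\iota_l\iota_k$ gives
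$$\mathcal W(R)=E(\rho)-\tfrac12\sum R_{ijkl}\,\iota_i^*\iota_j^*\iota_l\iota_k=E(\rho)-2\sum_a\epsilon_aL(\xi_a)L(\xi_a)^*.$$
Now use $[L(\xi),L(\xi)^*]=E(\xi\xi^T)-|\xi|^2$.

We also need an estimate that does not involve curvature.

**Lemma 1.** *Let $f_1,\dots,f_s$ be Hermitian matrices. There is a Hermitian unitary matrix $u$ such that, on $\Lambda\mathbb C^n$,*
$$\sum_jF(f_j)^2\le\sum_j\Big(\tfrac14\big(\operatorname{tr}(uf_j)\big)^2+\|f_j\|^2\Big).$$

*Proof.* The operator on the left preserves degree. Let $\phi$ be an eigenvector of pure degree for its largest eigenvalue $\kappa$. Among unit decomposable forms of that degree, choose $\eta$ maximizing $\operatorname{Re}\langle\eta,\phi\rangle$. Scale $\phi$ so that this maximum is 1.

Let $\pi$ be the orthogonal projection onto the subspace defined by $\eta$, and let $u=2\pi-1$. Put
$$\mu_j=\langle F(f_j)\eta,\eta\rangle=\tfrac12\operatorname{tr}(uf_j),\qquad B_j=F(f_j)-\mu_j.$$
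In a basis adapted to $\pi$ one finds $|B_j\eta|^2=\|(1-\pi)f_j\pi\|^2\le\frac12\|f_j\|^2$.

The form $e^{tB_j}\eta$ is decomposable for every real $t$. Hence
$$\operatorname{Re}\langle e^{tB_j}\eta,\phi\rangle\le|e^{tB_j}\eta|=1+t^2|B_j\eta|^2+O(t^3),$$
with equality at $t=0$. It follows that $\operatorname{Re}\langle B_j\eta,\phi\rangle=0$ and $\operatorname{Re}\langle B_j^2\eta,\phi\rangle\le2|B_j\eta|^2$. Therefore
$$\kappa=\sum_j\operatorname{Re}\langle(\mu_j+B_j)^2\eta,\phi\rangle\le\sum_j(\mu_j^2+\|f_j\|^2).\qquad\square$$

**Lemma 2.** *Let $\xi_a$ be mutually orthogonal nonzero 2-forms, and let $r=\sum_a\xi_a\xi_a^T$. Every unit $\psi\in\Lambda V$ satisfies*
$$\sum_{a,b}|F(\xi_a\xi_b^T)\psi|^2\le\sum_a|\xi_a|^4+\|r\|^2.$$

*Proof.* Write $\xi_a\xi_b^T=s_{ab}+\sqrt{-1}\,t_{ab}$ with $s_{ab},t_{ab}$ Hermitian. Taking adjoints interchanges $a$ and $b$, so
$$\sum_{a,b}F(\xi_a\xi_b^T)^*F(\xi_a\xi_b^T)=\sum_{a,b}\big(F(s_{ab})^2+F(t_{ab})^2\big).$$
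By Lemma 1 this is at most
$$\sum_{a,b}\big|\tfrac12\operatorname{tr}(\xi_b^Tu\,\xi_a)\big|^2+\sum_{a,b}\|\xi_a\xi_b^T\|^2.$$
The second sum equals $\|r\|^2$.

In the first sum write $\frac12\operatorname{tr}(\xi_b^Tu\,\xi_a)=|\xi_a||\xi_b|U_{ab}$. Left multiplication by $u$ is unitary on the space of complex matrices. By Bessel's inequality, every row and every column of $U$ has norm at most 1. Hence the first sum is at most
$$\tfrac12\sum_{a,b}(|\xi_a|^4+|\xi_b|^4)|U_{ab}|^2\le\sum_a|\xi_a|^4.\qquad\square$$

## 3. Proof of Theorem D

Suppose the theorem fails in dimension $n$. Then
$$-\delta:=\min\Big\{\langle\mathcal W(R)\psi,\psi\rangle+4\operatorname{tr}R_-\ :\ \operatorname{tr}|R|=1,\ \psi\in\Lambda V,\ |\psi|=1\Big\}<0,$$
where $R$ ranges over algebraic curvature operators. Fix a minimizing pair $(R,\psi)$. It has two properties.

* The form $\psi$ is a lowest eigenvector of $\mathcal W=\mathcal W(R)$ on the *whole* exterior algebra.
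* By homogeneity, every algebraic curvature operator $R'$ satisfies
$$\langle\mathcal W(R')\psi,\psi\rangle+4\operatorname{tr}R'_-+\delta\operatorname{tr}|R'|\ge0,\tag{5}$$
with equality for $R'=R$.

Write $R=\sum_a\epsilon_a\xi_a\otimes\xi_a$, where the $\xi_a$ are orthogonal eigenvectors for the nonzero eigenvalues $\lambda_a=\epsilon_a|\xi_a|^2$. Let $P$ and $N$ be the sets of indices with $\epsilon_a=1$ and $\epsilon_a=-1$. Put
$$m=\sum_a\xi_a\xi_a^T,\qquad r=\sum_{a\in N}\xi_a\xi_a^T,\qquad z=4r+\delta m.$$
These matrices are positive semidefinite, $m\ne0$, and $\rho=m-2r$. Abbreviate
$$E_a=E(\xi_a),\qquad E_{ab}=[E_a,E_b],\qquad L_a=L(\xi_a),\qquad F_{ab}=F(\xi_a\xi_b^T).$$
Then $E_a^*=-E_a$, $F_{ab}^*=F_{ba}$ and $E_{ab}=F_{ba}-F_{ab}$. We will obtain incompatible lower and upper bounds for
$$X=\sum_{a\in P,\ b\in N}|E_{ab}\psi|^2.$$

### Step 1. Varying the curvature operator

Let $h$ be symmetric. Put $\xi_a(t)=(1+th)\xi_a(1+th)$ and $R(t)=\sum\epsilon_a\xi_a(t)\otimes\xi_a(t)$. This is the pullback of the tensor $R$ by $1+th$, so it satisfies the Bianchi identity. Moreover,
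$$\operatorname{tr}R(t)_-\le\sum_{a\in N}|\xi_a(t)|^2,\qquad\operatorname{tr}|R(t)|\le\sum_a|\xi_a(t)|^2,$$
with equality at $t=0$. By (5), the smooth function
$$\langle\mathcal W(R(t))\psi,\psi\rangle+4\sum_{a\in N}|\xi_a(t)|^2+\delta\sum_a|\xi_a(t)|^2$$
has a minimum at $t=0$. Differentiate it using $\xi_a'(0)=\hat h\xi_a$, once with (2) and once with (4). This gives
$$\sum_a\epsilon_a\langle E(\hat h\xi_a)\psi,E_a\psi\rangle=-\operatorname{tr}(hz),\tag{6}$$
$$\sum_a\epsilon_a\Big(\langle L(\hat h\xi_a)\psi,L_a\psi\rangle+\langle L(\hat h\xi_a)^*\psi,L_a^*\psi\rangle\Big)=\operatorname{tr}\big(h(\rho+z)\big).\tag{7}$$

### Step 2. A lower bound for $X$

For a real matrix $f$ define $T(f):\Lambda V\to(\Lambda V)^{2n}$ by
$$T(f)\phi=\Big(\sum_jf_{ij}\iota_j\phi,\ \sum_jf_{ij}\iota_j^*\phi\Big)_{i=1}^n.$$
The anticommutation relations give
$$T(f)^*T(f')=\operatorname{tr}(f^Tf')+E(f^Tf'-f'^Tf).\tag{8}$$
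Let $D=\sum_a\epsilon_aT(\xi_a)E_a\psi$. By (8) and (6),
$$|T(z)\psi|^2=\|z\|^2,\qquad\langle T(z)\psi,D\rangle=\sum_a\epsilon_a\langle\psi,E(\hat z\xi_a)E_a\psi\rangle=\|z\|^2.$$
Hence $|D|^2\ge\|z\|^2$.

On the other hand, (8) gives $T(\xi_a)^*T(\xi_b)=2\langle\xi_a,\xi_b\rangle-E_{ab}$, so
$$|D|^2=2\sum_a|\lambda_a|\,|E_a\psi|^2+\sum_{a,b}\epsilon_a\epsilon_b\langle\psi,E_aE_{ab}E_b\psi\rangle.\tag{9}$$
Write
$$E_aE_{ab}E_b=E_{ab}E_aE_b+E\big([\xi_a,[\xi_a,\xi_b]]\big)E_b.$$
Since $E_{ab}=-E_{ba}$, the first term contributes $-\frac12\sum\epsilon_a\epsilon_b|E_{ab}\psi|^2$ to (9). For the second term, (3) gives
$$\sum_a\epsilon_a[\xi_a,[\xi_a,\xi_b]]=2\lambda_b\xi_b-\hat\rho\,\xi_b.$$
By (6), its contribution to (9) is $-2\sum_b|\lambda_b||E_b\psi|^2-\operatorname{tr}(\rho z)$. Thus
$$|D|^2=-\operatorname{tr}(\rho z)-\tfrac12\sum_{a,b}\epsilon_a\epsilon_b|E_{ab}\psi|^2.$$
Discarding the terms with $\epsilon_a=\epsilon_b$, we obtain
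$$X\ge\operatorname{tr}\big(z(\rho+z)\big).\tag{10}$$

### Step 3. An upper bound for $X$

Let $H$ be $\mathcal W$ minus its lowest eigenvalue. Then $H\ge0$ on $\Lambda V$ and $H\psi=0$. Consequently
$$\big\langle[L_b^*,[\mathcal W,L_b]]\psi,\psi\big\rangle=\langle HL_b\psi,L_b\psi\rangle+\langle HL_b^*\psi,L_b^*\psi\rangle\ge0.\tag{11}$$
Put $r_b=\xi_b\xi_b^T$. From (1) and (4),
$$[\mathcal W,L_b]=\sum_a\epsilon_a(L_aF_{ba}+F_{ba}L_a),\qquad[L_b^*,L_a]=-F_{ab},\qquad[L_b^*,F_{ba}]=L(\hat r_b\xi_a)^*.$$
Therefore
$$[L_b^*,[\mathcal W,L_b]]=\sum_a\epsilon_a\Big(L_aL(\hat r_b\xi_a)^*+L(\hat r_b\xi_a)^*L_a-F_{ab}F_{ba}-F_{ba}F_{ab}\Big).$$
Sum (11) over $b\in N$ and apply (7) with $h=r$. The result is
$$\sum_a\sum_{b\in N}\epsilon_a\big(|F_{ab}\psi|^2+|F_{ba}\psi|^2\big)\le\operatorname{tr}\big(r(\rho+z)\big).$$
Since $|E_{ab}\psi|^2\le2|F_{ab}\psi|^2+2|F_{ba}\psi|^2$, it follows that
$$X\le2\operatorname{tr}\big(r(\rho+z)\big)+4\sum_{a,b\in N}|F_{ab}\psi|^2.\tag{12}$$

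### Step 4. The contradiction

For $b\in N$, identity (3) and the inequality $|\operatorname{tr}(f^2)|\le\|f\|^2$ give
$$|\xi_b|^4=-\langle R\xi_b,\xi_b\rangle=-\tfrac12\sum_a\epsilon_a\operatorname{tr}\big((\xi_b\xi_a)^2\big)\le\tfrac12\sum_a\|\xi_b\xi_a\|^2=\tfrac12\operatorname{tr}(mr_b).$$
Combining this with (10), (12) and Lemma 2, we get
$$\operatorname{tr}\big((z-2r)(\rho+z)\big)\le2\operatorname{tr}(mr)+4\|r\|^2.$$
But $z-2r=2r+\delta m$ and $\rho+z=(1+\delta)m+2r$. So the left side equals
$$(2+4\delta)\operatorname{tr}(mr)+4\|r\|^2+\delta(1+\delta)\|m\|^2.$$
This is strictly larger than the right side, because $\delta>0$, $m\neq0$ and $\operatorname{tr}(mr)\ge0$. The contradiction proves Theorem D. $\square$

## 4. Curvature from the gradient term

For a unit $p$-form $\psi$, let $\gamma_{ij}=\langle\iota_i\psi,\iota_j\psi\rangle$. Then $0\le\gamma\le1$ and $\operatorname{tr}\gamma=p$. Choose an orthonormal eigenbasis of $\gamma$, with eigenvalues $\gamma_i$. Define nonnegative quadratic forms on $\Lambda^2V$ by
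$$A_\psi(\xi)=|E(\xi)\psi|^2,\qquad B_\psi(\xi)=\sum_{i<j}(\gamma_i-\gamma_j)^2\xi_{ij}^2,\qquad G_\psi=A_\psi+\frac1pB_\psi .$$
We also regard them as symmetric operators. By (2), $\operatorname{tr}(RA_\psi)=\langle\mathcal W(R)\psi,\psi\rangle$. In particular,
$$\operatorname{tr}G_\psi=p(n-p)+\frac{n\|\gamma\|^2-p^2}{p}.\tag{13}$$

A harmonic form $\omega$ on a closed manifold satisfies the Bochner formula
$$\int_M|\nabla\omega|^2+\langle\mathcal W(R)\omega,\omega\rangle=0.\tag{14}$$

**Proposition 3.** *Let $\omega$ be a harmonic $p$-form on a closed manifold, with $2\le p\le n/2$. Put $\psi=\omega/|\omega|$ where $\omega\ne0$. Then*
$$\int_{\{\omega\neq0\}}|\omega|^2\operatorname{tr}(RG_\psi)\le0.$$

*Proof.* Let $h$ be a symmetric 2-tensor with eigenvalues $h_i$. Integration by parts and the Ricci identity give the classical formula
$$\int_M\sum_{i<j}R_{ijij}(h_i-h_j)^2=\int_M|\operatorname{div}h|^2-\sum_{i,j,k}\nabla_ih_{jk}\nabla_jh_{ik},$$
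where the left integrand is computed in an eigenbasis of $h$. This is the curvature term studied in [BE] and [CMR]. Expanding $\sum(\nabla_ih_{jk}+\nabla_jh_{ki}+\nabla_kh_{ij})^2\ge0$ shows that $-\sum\nabla_ih_{jk}\nabla_jh_{ik}\le\frac12|\nabla h|^2$. Hence
$$\int_M\sum_{i<j}R_{ijij}(h_i-h_j)^2\le\int_M|\operatorname{div}h|^2+\tfrac12|\nabla h|^2.\tag{15}$$
By approximation in $W^{1,2}$, this also holds for Lipschitz $h$.

Let $f=|\omega|$ and $S_{ij}=\langle\iota_i\omega,\iota_j\omega\rangle$. Take $h=S/f=f\gamma$, extended by zero where $\omega=0$. As a function of $\omega$, this tensor is positively homogeneous of degree one and smooth away from zero. So $h$ is Lipschitz, and $\nabla h=0$ almost everywhere on $\{\omega=0\}$. The left side of (15) is $\int f^2\operatorname{tr}(RB_\psi)$. We estimate the right side at points where $f>0$.

Since $\sum\iota_i\nabla_i\omega=0$ and $\sum\iota_i^*\nabla_i\omega=0$,
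$$(\operatorname{div}S)_j=\sum_i\langle\omega,\iota_i^*\iota_j\nabla_i\omega\rangle=\langle\omega,\nabla_j\omega\rangle=f\,\nabla_jf.$$
Thus $\operatorname{div}h=(1-\gamma)\nabla f$, and $|\operatorname{div}h|\le|\nabla f|$.

Next write $\nabla_i\omega=(\nabla_if)\psi+\phi_i$ with $\phi_i\perp\psi$. Let $s$ be a symmetric matrix with $\|s\|=1$, and put
$$\mu=\langle E(s)\psi,\psi\rangle,\qquad\sigma=|(E(s)-\mu)\psi|.$$
The spectrum of $E(s)$ on $\Lambda^pV$ lies in $[\beta,\alpha]$, where $\alpha$ and $\beta$ are the sums of the $p$ largest and the $p$ smallest eigenvalues of $s$. Since $2p\le n$, we have $\alpha^2+\beta^2\le p$. The inequality $(\alpha-E(s))(E(s)-\beta)\ge0$ gives $\sigma^2\le(\alpha-\mu)(\mu-\beta)$. Therefore
$$\mu^2+2\sigma^2\le-\mu^2+2(\alpha+\beta)\mu-2\alpha\beta\le\alpha^2+\beta^2\le p.$$
Differentiating $h=S/f$ gives
$$\operatorname{tr}(s\nabla_ih)=\mu\nabla_if+2\langle(E(s)-\mu)\psi,\phi_i\rangle.$$
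Apply Cauchy–Schwarz and take the supremum over $s$. This yields $\|\nabla_ih\|^2\le p\big((\nabla_if)^2+2|\phi_i|^2\big)$. Since $p\ge2$,
$$|\operatorname{div}h|^2+\tfrac12|\nabla h|^2\le\Big(1+\frac p2\Big)|\nabla f|^2+p\sum_i|\phi_i|^2\le p\,|\nabla\omega|^2.$$
So (15) gives $\int f^2\operatorname{tr}(RB_\psi)\le p\int|\nabla\omega|^2$. Combine this with (14). $\square$

The next two lemmas compare the trace of $G_\psi$ with its largest eigenvalue.

**Lemma 4.** *If $p\ge2$ and $n-1\ge\frac{2p^3}{p-1}$, then $\operatorname{tr}G_\psi>(n-1)\lambda_{\max}(G_\psi)$ for every unit $p$-form $\psi$.*

*Proof.* Let $\xi$ be a unit 2-form. In a suitable orthonormal basis, $\xi=\sum_j\mu_je_{2j-1}\wedge e_{2j}$ with $\sum\mu_j^2=1$. Let $\Pi_j$ be the projection onto the span of $e_{2j-1},e_{2j}$.

The operators $x_j=\sqrt{-1}\,E(e_{2j-1}\wedge e_{2j})$ are Hermitian, commute, and have eigenvalues in $\{0,\pm1\}$. The square $x_j^2$ projects onto the span of the basis forms containing exactly one of $e_{2j-1},e_{2j}$. Hence $x_j^2\le E(\Pi_j)$, and $\sum_jx_j^2\le p$ on $p$-forms.

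Put $q_j=\langle x_j^2\psi,\psi\rangle$ and $q_{ij}=\langle x_i^2x_j^2\psi,\psi\rangle$. Then
$$q_j\le\min\{1,\operatorname{tr}(\Pi_j\gamma)\},\qquad|\langle x_ix_j\psi,\psi\rangle|\le q_{ij}\le q_i,\qquad\sum_jq_{ij}\le pq_i.$$
Let $\ell=A_\psi(\xi)=\sum\mu_i\mu_j\langle x_ix_j\psi,\psi\rangle$. By Cauchy–Schwarz,
$$\ell^2\le\sum_{i,j}q_{ij}^2\le p\sum_iq_i^2\le p^2.$$

Since $(\gamma_i-\gamma_j)^2\le\gamma_i^2+\gamma_j^2$, we have
$$B_\psi(\xi)\le\operatorname{tr}(\xi\xi^T\gamma^2)=\sum_j\mu_j^2\operatorname{tr}(\Pi_j\gamma^2).$$
Also $\operatorname{tr}(\Pi_j\gamma^2)\ge\frac12(\operatorname{tr}\Pi_j\gamma)^2\ge\frac12q_j^2$. Therefore
$$\|\gamma\|^2-B_\psi(\xi)\ge\frac12\sum_j(1-\mu_j^2)q_j^2\ge\frac12\Big(\frac{\ell^2}p-1\Big)\ge\ell-\frac{p+1}2.$$
Together with $\ell\le p$, this gives
$$\Delta:=p+\frac{\|\gamma\|^2}p-G_\psi(\xi)\ \ge\ p-\ell+\frac\ell p-\frac{p+1}{2p}\ \ge\ \frac{p-1}{2p}.$$
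By (13) and the hypothesis on $n$,
$$\operatorname{tr}G_\psi-(n-1)G_\psi(\xi)=(n-1)\Delta-p^2+\frac{\|\gamma\|^2}p>0.\qquad\square$$

**Lemma 5.** *If $n\ge4$ and $\psi$ is a unit 2-form, then $\operatorname{tr}G_\psi\ge(\frac{5n}4-3)\lambda_{\max}(G_\psi)$.*

*Proof.* Write $\psi=\sum\mu_je_{2j-1}\wedge e_{2j}$ with $\mu_1\ge\mu_2\ge\dots\ge0$, and put $\tau=\mu_1^2+\mu_2^2\le1$. Let $V_j$ be the corresponding planes. If $n$ is odd, include the remaining line as a last $V_j$, with $\mu_j=0$.

We have $E(\xi)\psi=[\xi,\psi]$, and $\gamma=\mu_j^2$ on $V_j$. So $A_\psi$ and $B_\psi$ vanish on each $\Lambda^2V_j$ and preserve each $V_i\wedge V_j$ with $i<j$. On the latter space,
$$G_\psi\le(\mu_i+\mu_j)^2+\tfrac12(\mu_i^2-\mu_j^2)^2\le(\mu_i+\mu_j)^2+(\mu_i-\mu_j)^2\le2\tau,$$
where we used $(\mu_i+\mu_j)^2\le2$. Since $\|\gamma\|^2\ge2(\mu_1^4+\mu_2^4)\ge\tau^2$, formula (13) gives
$$\operatorname{tr}G_\psi-2\tau\Big(\frac{5n}4-3\Big)\ge(1-\tau)\Big(2n-6-\frac{n\tau}2\Big)\ge0.\qquad\square$$

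## 5. Proofs of Theorems A, B and C

Passing to the orientation cover does not decrease Betti numbers, so we may assume that $M$ is oriented.

Given $k$, put $t=\lambda_{\lceil k\rceil}$. Then $\operatorname{tr}(R-t\,\mathrm{Id})_-=kt-\Sigma_k$, and $t\ge0$ whenever $\Sigma_k\ge0$. Theorem D, applied to the algebraic curvature operator $R-t\,\mathrm{Id}$, gives
$$\mathcal W(R)\ge\big(p(n-p)-4k\big)t+4\Sigma_k\qquad\text{on }\Lambda^p.\tag{16}$$
Similarly, if $G\ge0$ is an operator on $\Lambda^2$ with largest eigenvalue $c$, then $\operatorname{tr}((R-t\,\mathrm{Id})G)\ge-c\operatorname{tr}(R-t\,\mathrm{Id})_-$. Hence
$$\operatorname{tr}(RG)\ge(\operatorname{tr}G-kc)\,t+c\,\Sigma_k.\tag{17}$$

**Proof of Theorem B.** For $k=p(n-p)/4$, inequality (16) reads $\mathcal W(R)\ge4\Sigma_k$. By (14), every harmonic $p$-form is parallel, and it vanishes if $\Sigma_k>0$ at some point.

Now suppose that $R$ is $(n-4)$-positive. By Poincaré duality it suffices to treat $1\le p\le n/2$. If $p\le4$, then $R$ is $(n-p)$-positive, and $b_p=0$ by the theorem of [PW] stated in the introduction. If $p>4$, then $p(n-p)/4\ge n-4$, and the first part applies. $\square$

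**Proof of Theorem C.** Let $k=\frac{5n}4-3$. By Lemma 5 and (17), $\operatorname{tr}(RG_\psi)>0$ for every unit 2-form $\psi$. Proposition 3 then shows that every harmonic 2-form vanishes. Finally, $\frac{5n}4-3\ge n-1$ when $n\ge8$. $\square$

**Proof of Theorem A.** Take $k=n-1$, so that $t=\lambda_{n-1}\ge0$. At any point where $t=0$, the condition $\Sigma_{n-1}\ge0$ forces $\lambda_1=\dots=\lambda_{n-1}=0$.

Suppose that some Betti number $b_p$ with $0<p<n$ is nonzero. By duality there is a nonzero harmonic $p$-form $\omega$ with $1\le p\le n/2$. We must show that $t\equiv0$.

If $p=1$, then $\mathrm{Ric}\ge\Sigma_{n-1}\ge0$, so $\omega$ is parallel. At each point the forms $\omega\wedge v$ then span an $(n-1)$-dimensional subspace of $\ker R$. Thus $t\le0$, and so $t\equiv0$.

If $p\ge2$, we first show that $t=0$ wherever $\omega\ne0$.

* For $2\le p\le4$ we have $\frac{2p^3}{p-1}\le\frac{128}3<n-1$. By Lemma 4 and (17), $\operatorname{tr}(RG_\psi)\ge0$, with strict inequality where $t>0$. The claim follows from Proposition 3.
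* For $5\le p\le n/2$ we have $p(n-p)\ge5(n-5)>4(n-1)$. By (16), $\mathcal W(R)\ge0$ on $\Lambda^p$, and it is positive definite where $t>0$. The claim follows from (14).

Consequently $R\ge0$ wherever $\omega\neq0$, so $\langle\mathcal W(R)\omega,\omega\rangle\ge0$ on all of $M$. By (14), $\omega$ is parallel and hence vanishes nowhere. Therefore $t\equiv0$. $\square$

## References

[BE] M. Berger and D. Ebin, *Some decompositions of the space of symmetric tensors on a Riemannian manifold*, J. Differential Geom. 3 (1969), 379–392.

[BW] C. Böhm and B. Wilking, *Manifolds with positive curvature operators are space forms*, Ann. of Math. 167 (2008), 1079–1097.

[C] M. R. Christiansen, *Hilbert–Schmidt estimates for fermionic 2-body operators*, arXiv:2305.00834.

[CMR] G. Colombo, M. Mariani and M. Rigoli, *Tachibana-type theorems on complete manifolds*, arXiv:2202.09702.

[E] R. M. Erdahl, *Representability*, Int. J. Quantum Chem. 13 (1978), 697–718.

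[LP] X. Li and P. Petersen, *Tachibana's theorem revisited*, arXiv:2609.36226.

[M] D. Meyer, *Sur les variétés riemanniennes à opérateur de courbure positif*, C. R. Acad. Sci. Paris Sér. A 272 (1971), 482–485.

[P] W. A. Poor, *A holonomy proof of the positive curvature operator theorem*, Proc. Amer. Math. Soc. 79 (1980), 454–456.

[PW] P. Petersen and M. Wink, *New curvature conditions for the Bochner technique*, Invent. Math. 224 (2021), 33–54.

[T] D. J. Thouless, *Stability conditions and nuclear rotations in the Hartree–Fock theory*, Nuclear Phys. 21 (1960), 225–232.

[W] M. Wink, *A Thorpe trick for the Bochner technique*, arXiv:2609.11653.
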